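\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{conv}[theorem]{Conventions and Notations}

\newcommand\sO{{\mathcal O}}
\newcommand\sG{{\mathcal G}}
\newcommand\sH{{\mathcal H}}
\newcommand\sI{{\mathcal I}}
\newcommand\sP{{\mathcal P}}
\newcommand\sR{{\mathcal R}}
\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bP{{\mathbb P}}
\newcommand\fm{{\mathfrak m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}

\title{Non-algebraic deformations and the Betti numbers of hyperk\"ahler manifolds}
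\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a hyperk\"ahler manifold of dimension $2n$, by which we mean a simply connected compact
K\"ahler manifold whose holomorphic $2$-forms are the multiples of one symplectic form $\sigma$. Most
deformations of $X$ are very far from algebraic. A very general one contains no divisor, and is therefore
simple by a theorem of Campana, Oguiso and Peternell \cite[2.6]{COP10}. We shall use the scarcity of
subvarieties on these deformations to control the topology of $X$.

The guiding problem is the following well-known one; see \cite{Hu03}.

\begin{conjecture}\label{conj}
In each dimension there are only finitely many deformation types of hyperk\"ahler manifolds. In particular
their Betti numbers and their Chern numbers are bounded.
\end{conjecture}

The semi-ampleness of nef isotropic line bundles, expected in \cite{COP10}, has recently been proved by
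OpenAI \cite{OA26} and by Engel and Mauri \cite{EM26}. Together with the boundedness of Lagrangian
fibrations \cite{EFGMS25}, it gives Conjecture \ref{conj} for the manifolds with $b_2\geq 5$. This
approach needs an isotropic vector for the Beauville form $q_X$. If $b_2=3$, or if $b_2=4$ and $q_X$ is
anisotropic, then no deformation of $X$ has a Lagrangian fibration. Moreover, to our knowledge, no
numerical bound for the total Betti number has come out of this approach. Numerical bounds are known in
dimension $4$ by Guan \cite{Gu01}, for $b_2$ in all dimensions by Fu, Wang and Zheng \cite{FWZ26}, and for
$b_2$ and $b_5$ in dimension $6$ by \cite{FWWZ26}.

We prove the second assertion of Conjecture \ref{conj} in all dimensions. There is no assumption on
$b_2$, and the bounds are effective.

\begin{theorem}\label{betti}
There is an effectively computable number $C(n)$ such that every hyperk\"ahler manifold $X$ of dimension
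$2n$ satisfies
$$\sum_k b_k(X)\leq C(n).$$
\end{theorem}

\begin{theorem}\label{chern}
The Chern numbers of hyperk\"ahler manifolds of dimension $2n$ are bounded in absolute value by an
effectively computable function of $n$.
\end{theorem}

\begin{corollary}\label{cor}
In each dimension, hyperk\"ahler manifolds have only finitely many Hodge diamonds and lie in finitely many
complex cobordism classes. The Betti numbers of a compact K\"ahler manifold $Y$ are bounded in terms of
$\dim Y$ if $Y$ carries a holomorphic symplectic form, or if $c_1(Y)=0$ and $Y$ has algebraic dimension
$0$.
\end{corollary}

We do not obtain the finiteness of deformation types for $b_2\leq 4$, because our method does not bound
the lattice $H^2(X,\bZ)$ with its Fujiki form.

The proofs use neither Lagrangian fibrations nor any of the recent results quoted above. Theorem
\ref{betti} is a combination of the next two statements. The first concerns non-algebraic manifolds. We
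write $\pi:\bP(T_X)\to X$ for the bundle of one-dimensional quotients and put $\xi=c_1(\sO(1))$.

\begin{theorem}\label{generic}
Every hyperk\"ahler manifold of dimension $2n$ has a deformation $X$ of algebraic dimension $0$ carrying a
K\"ahler class $\alpha$ with the following properties.
\begin{enumerate}
\item $\int_X\alpha^{2n}$ is bounded by an effectively computable function of $n$.
\item $\int_Z\alpha^{\dim Z}\geq 2$ for every irreducible analytic set $Z\subset X$ of positive dimension.
\item $\xi+\pi^*\alpha$ is a K\"ahler class on $\bP(T_X)$.
\end{enumerate}
\end{theorem}

The second holds for arbitrary projective manifolds. As in \cite[6.2]{La04}, $E\langle A\rangle$ denotes
the twist of a vector bundle $E$ by a $\bQ$-divisor $A$.

\begin{theorem}\label{hodge}
Let $X$ be a complex projective manifold of dimension $d\geq2$ and $A$ an ample $\bQ$-divisor. Assume that
$T_X\langle A\rangle$ and $\Omega^1_X\langle A\rangle$ are ample, and that $A^{\dim Z}\cdot Z\geq1$ for
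all subvarieties $Z\subset X$. Then
$$h^q(X,\Omega^r_X)\leq C(d)\,(A^d)^d$$
for all $q$ and $r$, with an effectively computable constant $C(d)$.
\end{theorem}

The point is that the denominator of $A$ does not appear. The pairs $(X,A)$ as in Theorem \ref{hodge} with
bounded $A^d$ do not form a bounded family. Indeed, in our application $A$ is a rational approximation of
$\alpha$, and we have no control over its denominator.

\vskip .2cm \noindent
Several ingredients have a history. The volume bound in Theorem \ref{generic} is due to Hitchin and Sawon
\cite{HS01} and Jiang \cite{Ji23}. Our estimate for the curvature classes uses the Rozansky--Witten
formalism \cite{RW97}, \cite{Ka99} and Verbitsky's Lefschetz operators \cite{Ve96}; a related use of
$\mathfrak{sl}_2$ is made in \cite{Ji23}. The positivity of $\bP(T_X)$ for very general $X$ was studied by
Anella and H\"oring \cite{AH21}, and this bundle is used to bound $b_2$ in \cite{FWWZ26}. On the
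projective side we combine the method of Angehrn and Siu \cite{AS95} with the differentiation of sections
\cite{EKL95}, with Frobenius jets \cite{MS14}, and with Arapura's regularity of Frobenius pull-backs
\cite{Ar06}. Lemma \ref{GM} is an argument of Grauert--M\"ulich type.

Section 2 contains the curvature estimate and the proof of Theorem \ref{chern}. Theorem \ref{generic} is
proved in section 3. Sections 4 and 5, which are independent of hyperk\"ahler geometry, give Theorem
\ref{hodge}. In section 6 we put the two halves together.

\section{Curvature Classes on Hyperk\"ahler Manifolds}

In this section we show that the mean square of the curvature controls all characteristic classes.

\begin{conv}\label{conv}
(1) Throughout the paper, $C, C_1,\dots$ are positive constants which depend only on the dimension and can
be computed from it. The value of $C$ may change from line to line.

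\vskip .2cm \noindent
(2) In sections 2 and 3, $X$ is a hyperk\"ahler manifold of dimension $2n$ with a fixed Ricci-flat
K\"ahler form $\omega$. The metric is K\"ahler for a sphere of complex structures, and the unit
quaternions $SU(2)$ act on forms and on the cohomology ring.

Let $M$ be a compact connected Riemannian manifold with a parallel quaternionic structure, of complex
dimension $2k>0$. It need not be simply connected. A {\it hyperk\"ahler immersion} $\iota:M\to X$ is an
isometric immersion compatible with the quaternionic structures. Such a map is totally geodesic, so $T_M$
is a parallel direct summand of $\iota^*T_X$.

A hermitian holomorphic bundle on $M$ is {\it hyperholomorphic} if its curvature is $SU(2)$-invariant. It
is then Hermite--Einstein of degree $0$. All tensor bundles of $\iota^*T_X$ are hyperholomorphic.

\vskip .2cm \noindent
(3) We put $S=\Sym^3\Omega^1_X$. The quaternionic structure gives parallel antilinear isometries $J$, with
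$J^2=-1$, of $\Omega^1_X$, of $\Lambda^{0,1}_X$ and of $S$. If $(\varphi_b,J\varphi_b)$ is a unitary frame
of $\Lambda^{0,1}_X$, then
$$\lambda=\sum_b\varphi_b\wedge J\varphi_b$$
is a non-zero constant multiple of $\overline\sigma$. Under a hyperk\"ahler immersion it pulls back to the
corresponding form on $M$. We denote by $\kappa:S\otimes S\to\sO_X$ the parallel symplectic pairing for
which any unitary frame $(e_a,Je_a)$ of $S$ is symplectic, with $\kappa(e_a\otimes Je_a)=1$.

\vskip .2cm \noindent
(4) The curvature of $T_X$ is the image of a $\overline\partial$-closed $(0,1)$-form $R$ with values in
$S$ under a parallel map $S\to\Omega^1_X\otimes{\rm End}\,T_X$, given by raising an index with $\sigma$.
We need two standard facts \cite{RW97}, \cite{Ka99}, \cite{HS01}. First, $R$ is {\it real}: after
multiplication by a constant of modulus one it is fixed by $J\otimes J$. So locally
$$R=\sum_a(\rho_a\otimes e_a+J\rho_a\otimes Je_a)$$
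with $(0,1)$-forms $\rho_a$. Second, $R$ satisfies the {\it Jacobi identity}: if
$\{\ ,\ \}:S\otimes S\to\Sym^4\Omega^1_X$ is the fibrewise Poisson bracket, then the $(0,2)$-form
$\{R,R\}$ is $\overline\partial$-exact.
\end{conv}

\begin{setup}\label{norm}
Since $H^2(X,\sO_X)=\bC[\lambda]$, the $\overline\partial$-closed form
$\kappa(R\wedge R)=2\sum\rho_a\wedge J\rho_a$ is cohomologous to $\theta\lambda$ for some number $\theta$.
Taking the $L^2$ product with $\lambda$ gives
$$\Vert R\Vert^2=\theta\, n\vol(X).$$
As $X$ is not flat, $\theta>0$. {\it We rescale the metric so that $\theta=1$.}

By \cite{HS01}, the quotient $\Vert R\Vert^{2n}/\vol(X)^{n-1}$ is an explicit constant, depending only on
$n$, times $\int_X\td(X)^{1/2}$. By \cite{Ji23} this integral is at most $1$. Hence
$$\vol(X)\leq C.$$
\end{setup}

The estimate on which everything rests is:

\begin{theorem}\label{curv}
Let $\iota:M\to X$ be a hyperk\"ahler immersion with $\dim M=2k$, and put $r=\iota^*R$. Let $m\leq 2k$ and
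let $P:\iota^*S^{\otimes m}\to\Omega^m_M$ be a parallel bundle map of pointwise norm at most $1$. Then the
harmonic part of the $(m,m)$-form $P(r^{\wedge m})$ has $L^2$ norm at most $C\vol(M)^{1/2}$. In particular
$$\Big\vert\int_MP(r^{\wedge m})\wedge\omega^{2k-m}\Big\vert\leq C\vol(M).$$
\end{theorem}

\begin{proof}
We omit $\iota^*$. For a hyperholomorphic bundle $W$ on $M$, let $\sH^q(W)$ be the space of harmonic
$(0,q)$-forms with values in $W$, and let ${\bf H}$ be the harmonic projection. Let $L$ be the exterior
product with $\lambda$ and $\Lambda$ its adjoint. These operators commute with the Laplacian \cite{Ve96},
and $[\Lambda,L]=k-q$ on $(0,q)$-forms. Parallel bundle maps also commute with ${\bf H}$.

For a $(0,1)$-form $\rho$, write $\epsilon(\rho)$ for the exterior product with $\rho$ and $i(\rho)$ for
its adjoint. From $\Lambda=\sum i(J\varphi_b)\,i(\varphi_b)$ we get
$[\Lambda,\epsilon(\rho)]=i(J\rho)$. Consider the pointwise operators
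$$u=\sum_a\big(\epsilon(\rho_a)\otimes e_a+\epsilon(J\rho_a)\otimes Je_a\big),\qquad
v=[\Lambda,u]=\sum_a\big(i(J\rho_a)\otimes e_a-i(\rho_a)\otimes Je_a\big)$$
from $W$-valued forms to $S\otimes W$-valued forms. Thus $u$ is the exterior product with $r$. We may
apply them to an $S\otimes W$-valued form $z=\sum(e_a\otimes x_a+Je_a\otimes y_a)$ and contract with
$\kappa$. This gives
$$\kappa uz=\sum_a\big(\epsilon(\rho_a)y_a-\epsilon(J\rho_a)x_a\big)=-v^*z,\qquad
\kappa vz=\sum_a\big(i(J\rho_a)y_a+i(\rho_a)x_a\big)=u^*z.$$
Now pass to harmonic forms and put
$$U={\bf H}u:\sH^q(W)\to\sH^{q+1}(S\otimes W),\qquad V={\bf H}v:\sH^q(W)\to\sH^{q-1}(S\otimes W).$$
Then $V=[\Lambda,U]$, $\kappa U=-V^*$ and $\kappa V=U^*$. Since $U$ is the cup product with the class of
$r$, the normalisation (\ref{norm}) says that $\kappa UU=L$. We take the commutator of this identity with
$\Lambda$ and obtain
$$U^*U-V^*V=k-q\quad\text{on }\sH^q(W).\eqno(*)$$

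Let $a_q$ be the supremum, over all $W$, of the square of the operator norm of $U$ on $\sH^q(W)$, and put
$a_{-1}=0$. The adjoint of $V$ on $\sH^q(W)$ is $-\kappa U$ on $\sH^{q-1}(S\otimes W)$, and
$\Vert\kappa\Vert^2=\rk S$. So $(*)$ yields
$$a_q\leq(\rk S)\,a_{q-1}+k,$$
and $a_q\leq C$ for all $q$ by induction. Finally ${\bf H}(r^{\wedge m})=U^m(1)$ and
$\Vert1\Vert^2=\vol(M)$. This proves the first assertion. The second follows from the Cauchy--Schwarz
inequality, since the integral depends only on the Dolbeault class.
\end{proof}

\begin{corollary}\label{char}
For any hyperk\"ahler immersion $\iota:M\to X$, the Chern numbers of $M$ are at most $C\vol(M)$ in
absolute value. The harmonic representative of $c_2(\iota^*T_X)$ has $L^2$ norm at most $C\vol(M)^{1/2}$.
\end{corollary}

\begin{proof}
Products of Chern forms of $\iota^*T_X$, or of its parallel summand $T_M$, are of the form
$P(r^{\wedge m})$ with $P$ parallel of norm at most $C$.
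\end{proof}

Taking $M=X$ and using (\ref{norm}), we obtain Theorem \ref{chern}.

\section{Subvarieties of non-algebraic Hyperk\"ahler Manifolds}

We keep the normalisation (\ref{norm}). Our first aim is:

\begin{theorem}\label{volume}
For every hyperk\"ahler immersion $\iota:M\to X$ one has $\vol(M)\geq1/C$.
\end{theorem}

If $M$ has a non-zero Chern number, this follows from (\ref{char}). The difficulty is therefore with
tori, and we need two lemmas.

\begin{lemma}\label{cubic}
If $f$ is a non-zero element of a fibre of $S$, then $\{f,Jf\}\neq0$.
\end{lemma}

\begin{proof}
Choose a unitary basis in which the symplectic form is proportional to the standard real matrix
$(\varepsilon_{ab})$. We sum over repeated indices. Then $f$ is a symmetric tensor $(f_{abc})$, and up to
sign $(Jf)_{abc}=\varepsilon_{aa'}\varepsilon_{bb'}\varepsilon_{cc'}\overline{f_{a'b'c'}}$. Let $f_e$ be
the quadric $(f_{abe})_{a,b}$. Up to a non-zero factor, $\{f,Jf\}$ is the symmetrisation of the tensor
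$$P=\sum_ef_e\otimes Jf_e,\qquad
P_{abcd}=f_{abe}\,\varepsilon_{cc'}\varepsilon_{dd'}\overline{f_{c'd'e}}.$$
The squared norm of the symmetrisation is the mean of $\langle P,\tau P\rangle$ over the $24$
permutations $\tau$ of the indices. On quadrics $J$ is an antilinear isometric involution. So each of the
four permutations preserving both pairs $\{a,b\}$ and $\{c,d\}$ contributes
$\sum_{e,g}\vert\langle f_e,f_g\rangle\vert^2>0$. Each of the four which exchange the pairs contributes
$\sum_{e,g}\vert\langle f_e,Jf_g\rangle\vert^2\geq0$. Each of the other sixteen contributes
$$P_{abcd}\overline{P_{acbd}}=N_{ae,dg}\overline{N_{ag,de}},\qquad\text{where }
N_{ae,dg}=f_{aeb}\,\varepsilon_{bb'}f_{b'dg}.$$
The tensor $N$ is symmetric in each pair of indices and changes sign when the pairs are exchanged. Hence
the relabelling $a\leftrightarrow e$, $d\leftrightarrow g$ changes the sign of the last sum, and this sum
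is zero. So the symmetrisation of $P$ has positive norm.
\end{proof}

\begin{lemma}\label{flat}
If $\iota:T\to X$ is a hyperk\"ahler immersion of a flat torus, then $c_2(\iota^*T_X)\neq0$ in
$H^4(T,\bQ)$.
\end{lemma}

\begin{proof}
Otherwise the Hermite--Einstein bundle $\iota^*T_X$ is flat by the Kobayashi--L\"ubke inequality
\cite{Kb87}. Harmonic forms with values in its tensor bundles are then parallel. So the harmonic part
$r_0$ of $\iota^*R$ is parallel and real. At a point of $T$ we can write
$$r_0=\sum_b(\varphi_b\otimes f_b+J\varphi_b\otimes Jf_b),$$
where $(\varphi_b,J\varphi_b)$ is a unitary basis of $\Lambda^{0,1}_T$ and the $f_b$ are cubics. By the
Jacobi identity, the parallel form $\{r_0,r_0\}$ is $\overline\partial$-exact, hence zero. Its coefficient
at $\varphi_b\wedge J\varphi_b$ is $2\{f_b,Jf_b\}$. Therefore $r_0=0$ by (\ref{cubic}). But
$\kappa(r_0\wedge r_0)$ represents the non-zero class $[\iota^*\lambda]$, a contradiction.
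\end{proof}

\begin{proof}[Proof of \ref{volume}]
(1) By the decomposition theorem \cite{Be83}, $M=(T\times Y)/\Gamma$. Here $T$ is a flat torus, $Y$ is a
product of hyperk\"ahler manifolds, and the finite group $\Gamma$ acts freely and diagonally, preserving
the metrics and the quaternionic structures. By Minkowski's bound for finite groups of integral matrices,
the elements acting on $T$ by translations form a subgroup of index at most $C$. We may replace $\Gamma$ by
this subgroup. Then we have a fibration
$$f:M\to B=T/\Gamma$$
over a torus, which is locally a Riemannian product. Its fibre $F$ is an \'etale quotient of $Y$, and
$\vol(M)=\vol(B)\vol(F)$, a point having volume $1$.

We have $1\leq\chi(\sO_F)\leq\chi(\sO_Y)\leq2^n$. By Riemann--Roch and (\ref{char}), applied to $F\to X$,
it follows that $\vol(F)\geq1/C$. It remains to bound $\vol(B)$ from below, and we may assume that
$\dim B>0$.

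\vskip .2cm \noindent
(2) Consider the class
$$c=f_*\big(c_2(\iota^*T_X)\cdot\td_{\dim F}(T_{M/B})\big)\in H^4(B,\bQ),$$
whose denominator is at most $C$. Its pull-back to $T$ is $\chi(\sO_F)$ times the second Chern class of
$T_X$ along the hyperk\"ahler immersion $T\times\{y\}\to X$. We clear the denominator and view $c$ as a
constant $4$-form on $B$. It is integral and $SU(2)$-invariant. Its pointwise norm is at most $C$ by
(\ref{char}). By (\ref{flat}), its restriction to any quaternionic subtorus of positive dimension is
non-zero.

\vskip .2cm \noindent
(3) Put $H=H^1(B,\bQ)$. We claim that $c\in\Lambda^4H$ is semistable under $SL(H)$. Suppose not. By
Kempf's theorem \cite[3.4, 4.2]{Ke78}, there is a one-parameter subgroup driving $c$ to $0$ whose
parabolic subgroup is defined over $\bQ$ and contains the stabiliser of $c$. So its weight filtration on
$H$ is rational and $SU(2)$-stable. The quotient $H_0$ of lowest weight is therefore the first cohomology
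of a quaternionic subtorus. This lowest weight is negative, whereas $c$ has only components of positive
weight. Hence $c$ maps to zero in $\Lambda^4H_0$, contradicting (2).

\vskip .2cm \noindent
(4) For each $N\leq4n$, fix once and for all a finite set of homogeneous polynomials of positive degree,
with integer coefficients, which generate the $SL_N$-invariants of $\Lambda^4\bC^N$. Take $N=\dim H$. By
(3), one of these polynomials, say of degree $D$, does not vanish at $c$. Its value in an integral basis is
a non-zero integer. Its value in an orthonormal basis has modulus at most $C$. The first value is
$\pm\vol(B)^{4D/N}$ times the second. Thus $\vol(B)\geq1/C$.
\end{proof}

\begin{setup}\label{gen}
We now change the complex structure, keeping the metric. For all but countably many complex structures in
the twistor sphere, every integral class of type $(p,p)$ is $SU(2)$-invariant. We give $X$ such a
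structure, and $\omega$ is now its K\"ahler form. The normalisation (\ref{norm}) depends only on the
metric, so it is unaffected.

By Verbitsky \cite{Ve95}, every irreducible analytic set $Z\subset X$ is then trianalytic. By
\cite{Ve99}, if $\dim Z>0$, its normalisation $M$ is smooth and $M\to X$ is a hyperk\"ahler immersion. In
particular $X$ contains no divisor, so its algebraic dimension is $0$.
\end{setup}

\begin{theorem}\label{nef}
In the situation (\ref{gen}), the class $\xi+t\pi^*[\omega]$ is K\"ahler for all $t\geq C$.
\end{theorem}

\begin{proof}
The class is K\"ahler for $t\gg0$. By Demailly and P\u aun \cite{DP04}, the K\"ahler cone is a connected
component of the set of real $(1,1)$-classes with positive top power on every irreducible analytic set. So
it suffices to prove that
$$\int_Z(\xi+t\pi^*\omega)^{\dim Z}>0$$
for all $t\geq C$ and all irreducible $Z\subset\bP(T_X)$. This is clear if $\pi(Z)$ is a point. Otherwise
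let $\iota:M\to X$ be the normalisation of $\pi(Z)$, with $\dim M=2k$. We replace $Z$ by its strict
transform in $\bP(\iota^*T_X)$.

We first show that $Z$ is invariant under parallel transport along $M$. For each $l$, the sheaf
$$\sI_l=\pi_*(\sI_Z(l))\subset\Sym^l\iota^*T_X$$
is saturated, since $Z$ is integral and dominates $M$. Its degree is
$\int_X\iota_*c_1(\sI_l)\cdot\omega^{2k-1}$. The class $\iota_*c_1(\sI_l)$ is $SU(2)$-invariant by
(\ref{gen}), and some element of $SU(2)$ sends $\omega$ to $-\omega$. So the degree is zero. A saturated
subsheaf of degree zero in a Hermite--Einstein bundle of degree zero is a parallel subbundle
\cite[V.8]{Kb87}. This proves the invariance.

The connection splits the tangent bundle of $\bP(\iota^*T_X)$. In this splitting the Chern form of $\xi$
is the sum of the vertical Fubini--Study form and of a horizontal form. At a point $z$ over $x\in M$, the
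horizontal form is $\ell_z(r)$, where $\ell_z:S_{\iota(x)}\to\Omega^1_{M,x}$ is a linear map of norm at
most $C$, compatible with parallel transport. Let $e$ and $\delta$ be the dimension and the degree of the
fibres $Z_x$. Integration along the fibres gives
$$\int_Z(\xi+t\pi^*\omega)^{e+2k}=\binom{e+2k}{e}\,\delta\,
\sum_{m=0}^{2k}\binom{2k}{m}t^{2k-m}\int_MP_m(r^{\wedge m})\wedge\omega^{2k-m}.$$
Here $P_0=1$, and $P_m$ is, up to sign, the mean of $\ell_z\wedge\dots\wedge\ell_z$ over $z\in Z_x$ for
the Fubini--Study volume. By the invariance of $Z$, the map $P_m$ is parallel. Its norm is at most $C$,
whatever the value of $\delta$. The term $m=0$ of the sum equals $(2k)!\,t^{2k}\vol(M)$. By (\ref{curv}),
the other terms are bounded by $Ct^{2k-1}\vol(M)$ for $t\geq1$. So the sum is positive for $t\geq C$.
\end{proof}

Theorem \ref{generic} now follows from (\ref{norm}), (\ref{volume}), (\ref{gen}) and (\ref{nef}), with
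$\alpha=C[\omega]$.

\section{Seshadri Constants}

In this section and the next, $X$ is a smooth projective variety of dimension $d\geq2$. We begin the proof
of Theorem \ref{hodge} with a lower bound for the Seshadri constants $\varepsilon(A,x)$.

\begin{theorem}\label{sesh}
Under the assumptions of Theorem \ref{hodge}, $\varepsilon(A,x)\geq1/C$ for every point $x\in X$.
\end{theorem}

The proof is given at the end of the section. It goes through positive characteristic.

\begin{setup}\label{charp}
(1) Fix $k$ such that $H=kA$ is a very ample divisor. We stress that the constants $C$ do not depend on
$k$. The $\bQ$-twisted bundles $\Omega^i_X\langle iA\rangle$, $1\leq i\leq d$, and the divisor $dA-K_X$ are
ample.

By a {\it reduction} of $X$ we mean the following. We spread out $X$, $H$ and finitely many further data
over a finitely generated subring of $\bC$. We take the fibre over a general closed point, and extend
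scalars to an uncountable algebraically closed field, of characteristic $p$ say. The ampleness statements
above are preserved. We keep the same letters for the reduction.

\vskip .2cm \noindent
(2) On a reduction, let $Q=p^e$ and let $F$ be the $e$-th power of the absolute Frobenius. The meaning of
``$Q\gg0$'' is allowed to depend on all the data. For an ideal $\sI$, we write $\sI^{[Q]}$ for the ideal
generated by the $Q$-th powers of its elements.

\vskip .2cm \noindent
(3) A rational representation $V$ of $GL_d$ gives a vector bundle associated with $\Omega^1_X$, again
denoted by $V$. We call $V$ {\it $Q$-small} if all its weights $\mu$ satisfy $\vert\mu_i\vert\leq Q$ and
$\vert\mu_i-\mu_j\vert\leq Q$. The dual of a $Q$-small representation is $Q$-small. Examples are
$F^*\Omega^r_X$ and the truncated symmetric powers $V_j$, that is, the graded pieces of the quotient of
$\Sym\Omega^1_X$ by the $Q$-th powers of the linear forms.

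\vskip .2cm \noindent
(4) For a line bundle $M$ we put
$$\sP(M)=F^*F_*M={\rm pr}_{1*}\big({\rm pr}_2^*M\otimes\sO_{X\times X}/\sI_\Delta^{[Q]}\big).$$
The powers of $\sI_\Delta$ filter $\sP(M)$, with graded pieces $M\otimes V_j$.

\vskip .2cm \noindent
(5) We write $\reg$ for the Castelnuovo--Mumford regularity with respect to $H$. For vector bundles one has
$\reg(E\otimes E')\leq\reg E+\reg E'+c$, where $c$ depends only on $(X,H)$ \cite{Ar06}.
\end{setup}

\begin{lemma}\label{reg}
On a reduction, for $Q\gg0$, every $Q$-small bundle $V$ satisfies $\reg V\leq CQ/k$.
\end{lemma}

\begin{proof}
Let $\phi:{\rm Fl}\to X$ be the flag bundle of $\Omega^1_X$, and let $L_\nu$ be the line bundle attached
to a weight $\nu$. We use standard facts from \cite{Ja03}. If $\nu$ is dominant, then $L_\nu$ has no
higher direct images (Kempf). If $\nu_i-\nu_{i+1}=-1$ for some $i$, then all its direct images vanish.

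\vskip .2cm \noindent
(1) We claim that there is a number $c$, independent of $N$, such that
$$H^i({\rm Fl},L_\nu\otimes\phi^*H^l)=0$$
for all $i>0$, all dominant $\nu$ with $\max\vert\nu_j\vert\leq N$, and all $l\geq C_1N/k+c$.

The line bundle $L_j$ of the $j$-th fundamental weight is a quotient of $\phi^*\Omega^j_X$, so
$L_j+j\phi^*A$ is nef. Also $dA\pm K_X$ is nef. Hence, for a suitable $C_1$, the class of
$L_\nu\otimes\phi^*H^l$ is the sum of
$$\sum_{j<d}(\nu_j-\nu_{j+1})(L_j+j\phi^*A)+(kl-C_1N)\phi^*A$$
and of a nef class from $X$. Suppose we have a sequence of counterexamples with $kl-C_1N\to\infty$. Passing
to a subsequence, each difference $\nu_j-\nu_{j+1}$ is constant or tends to infinity. Let ${\rm Fl}'$ be
the partial flag bundle defined by the indices of the second kind. Then $L_\nu\otimes\phi^*H^l$ is the
product of two factors. One is a fixed line bundle without higher direct images on ${\rm Fl}'$. The other
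is the pull-back of a line bundle on ${\rm Fl}'$ which eventually exceeds any given ample class by a nef
class. This contradicts Fujita's vanishing theorem \cite[1.4.35]{La04}, which holds in any characteristic.

\vskip .2cm \noindent
(2) Let $\nu_0=(Q-1)(d-1,\dots,1,0)$ and $\St=\phi_*L_{\nu_0}$. This is the bundle associated with the
Steinberg module. That module is simple, so $\St^*$ is the twist of $\St$ by $K_X^{-(Q-1)(d-1)}$. By (1),
both $\St$ and $\St^*$ have regularity at most $CQ/k$ for $Q\gg0$. The same holds for $V\otimes\St$.
Indeed, $\phi^*V\otimes L_{\nu_0}$ is filtered by the $L_{\mu+\nu_0}$, where $\mu$ runs through the
weights of $V$, and the successive differences of $\mu+\nu_0$ are at least $-1$.

\vskip .2cm \noindent
(3) Put $B=\St\otimes\St^*$. The trace $B\to\sO_X$ is surjective. So the complex
$$\dots\to V\otimes B^{\otimes2}\to V\otimes B\to V\to0,$$
whose differentials are the alternating sums of the traces, is exact. By (2) and (\ref{charp})(5), we have
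$\reg(V\otimes B^{\otimes j})\leq CQ/k$ for $1\leq j\leq d$. Only these terms matter for the higher
cohomology of the twists of $V$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of \ref{sesh}]
(1) We start over $\bC$. All subvarieties have degree at least $1$. So the theorem of Angehrn and Siu, in
the form \cite[6.4]{Ko97}, gives an effective $\bQ$-divisor $D\equiv\beta A$ with $\beta\leq d(d+1)$ such
that $x$ is an isolated point of the non-klt locus of $(X,D)$. After decreasing $D$ by a scalar factor, we
may assume that the pair is log canonical at $x$. Then there is a divisorial valuation $v$ with centre $x$
such that $v(D)=a$, where $a$ is the log discrepancy of $v$ over $X$.

Choose a rational number $0<\eta<1$ with $\eta a<1/k$, and write $(1-\eta)D=c\cdot{\rm div}(f)$, where $f$
is a section of a line bundle. This divisor is klt at $x$.

\vskip .2cm \noindent
(2) We pass to a reduction, including $x$, $f$ and $v$ among the data. Let $\fm$ be the maximal ideal at
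$x$. By \cite{HY03}, the test ideal of $f^c$ at $x$ is the reduction of the multiplier ideal, and hence
trivial. This means that $f^{\lceil cQ\rceil}\notin\fm^{[Q]}$ for $Q\gg0$.

Choose sections $z_1,\dots,z_d$ of $H$ which give local parameters at $x$. Let $z^\gamma$ be a monomial of
maximal degree such that $g=z^\gamma f^{\lceil cQ\rceil}\notin\fm^{[Q]}$. Then $\fm g\subset\fm^{[Q]}$. So,
up to a non-zero scalar,
$$g\equiv(z_1\cdots z_d)^{Q-1}\mod\fm^{[Q]}.$$
By Fedder's criterion the pair $(X,\frac1{Q-1}{\rm div}(g))$ is $F$-pure at $x$, and hence log canonical
there \cite{HW02}. Therefore
$$\vert\gamma\vert+Q(1-\eta)a\leq v(g)\leq Qa,$$
and $\vert\gamma\vert\leq Q/k$. Thus, for $Q\gg0$, $g$ is a global section of a line bundle
$M_0\equiv mA$ with $m\leq CQ$.

\vskip .2cm \noindent
(3) Now we differentiate $g$. Let $M=M_0\otimes H^l$ with $l=\lceil CQ/k\rceil$, the constant being that
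of (\ref{reg}). Let $\sP_j$ be the quotient of $\sP(M_0)$ by the image of $\sI_\Delta^{j+1}$. The bundle
${\mathcal Hom}(\sP_j,M)$ is filtered by the $V_i^*\otimes H^l$. By (\ref{reg}) it is $0$-regular, hence
globally generated. Its sections are differential operators $M_0\to M$, of the local form
$$\sum_{\vert\mu\vert\leq j,\ 0\leq\mu_i<Q}u_\mu\,\partial^{[\mu]}.$$
Here the $\partial^{[\mu]}$ are the divided partial derivatives. They are linear over $Q$-th powers, so
they preserve $\fm^{[Q]}$.

Given a multi-index $\nu$ with $0\leq\nu_i<Q$, take $j=\vert\nu\vert$ and choose a global operator with
$u_\nu(x)=1$ and $u_\mu(x)=0$ for $\mu\neq\nu$. Recall that $\binom{Q-1}{i}\equiv\pm1$ modulo $p$. So this
operator sends $g$ to a section of $M$ which, modulo $\fm^{[Q]}$, equals
$$\pm\prod_iz_i^{Q-1-\nu_i}+\text{terms of higher degree}.$$
These sections span $M\otimes\sO_X/\fm^{[Q]}$. In particular $M$ separates $(Q-1)$-jets at $x$, and
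therefore $\varepsilon(M,x)\geq Q-1$.

Since $M\equiv m'A$ with $m'\leq CQ$, we conclude that $CA-E$ is ample on the blow-up of the reduction at
$x$, where $E$ is the exceptional divisor. Ampleness is an open condition, so the same is true over $\bC$.
\end{proof}

\section{A Bound for the Hodge Numbers}

In this section we prove Theorem \ref{hodge}. The Frobenius direct image of a line bundle will play the
role of a very ample line bundle of class $CA$, which in general does not exist.

For a vector bundle $E$ on a smooth projective curve in characteristic $p$, let $L_{\max}(E)$ be the limit
of $p^{-s}\mu_{\max}(E^{(s)})$, where $E^{(s)}$ is the $s$-th Frobenius pull-back. We recall from
\cite{Lg04} that $L_{\max}(E\otimes E')\leq L_{\max}(E)+L_{\max}(E')$. Moreover $L_{\max}-\mu_{\max}$ is
non-negative and bounded in terms of the rank and the genus.

\begin{lemma}\label{GM}
Let $\sG$ be a vector bundle on a smooth projective curve over an algebraically closed field, and let
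$W\otimes\sO\to\sG$ be a surjection, with $W$ a finite-dimensional vector space. Let $a<\rk\sG$, let
$\varphi\in W^a$ be general, and let $\sR$ be the cokernel of $\varphi:\sO^a\to\sG$. If $\sR^-$ denotes the
last quotient of the Harder--Narasimhan filtration of $\sR$, then
$$\mu_{\max}(\sR)\leq\max\{\mu_{\max}(\sG),\ \mu_{\max}(\sR^-\otimes\sR^-)\}.$$
\end{lemma}

\begin{proof}
The sheaf $\sR$ is locally free and globally generated. If it is semistable, then
$\mu(\sR)\leq2\mu(\sR)=\mu(\sR\otimes\sR)$ and we are done. Otherwise its maximal destabilising subbundle
$\sR^+$ maps to zero in $\sR^-$. We may assume that $\mu(\sR^+)>\mu_{\max}(\sR^-\otimes\sR^-)$. Let
$\sG^+\subset\sG$ be the preimage of $\sR^+$. It suffices to show that the sequence
$$0\to\sO^a\to\sG^+\to\sR^+\to0$$
splits, for then $\sR^+$ embeds into $\sG$.

Over a dense open subset of $W^a$ the Harder--Narasimhan filtrations form a flat family
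\cite[2.3.2]{HL10}. So for every first order deformation $\varphi+\epsilon\psi$, the subbundle $\sG^+$
deforms to a subbundle containing the image of $\varphi+\epsilon\psi$. In other words, the map
$\sO^a\to\sG/\sG^+$ induced by $\psi$ extends to $\sG^+$.

Let $w_1,\dots,w_N$ be a basis of $W$ and let $\ell:\sO^a\to\sO$ be a coordinate. We apply the above to
$\psi=w_i\cdot\ell$ for all $i$ and project to $\sR^-$. This gives a map
$$u:\sG^+\to B=(\sR^-)^{\oplus N}\quad\text{with}\quad u\circ\varphi=s\cdot\ell,$$
where $s=(w_1,\dots,w_N)$ is a nowhere vanishing section of $B$. Hence $u$ induces a map
$\sR^+\to B/\sO s$. The bundle $B/\sO s$ embeds into $B\otimes B$ by $b\mapsto b\otimes s-s\otimes b$. By
our assumption on the slopes, the induced map is zero. So $u$ takes its values in $\sO s$, which means that
$\ell$ extends to $\sG^+$. As this holds for all coordinates $\ell$, the sequence splits.
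\end{proof}

\begin{proof}[Proof of Theorem \ref{hodge}]
By (\ref{sesh}) there is an integer $C_2$ such that $C_2A-E$ is ample on the blow-up of $X$ at any point.
So the corresponding divisor on the blow-up of $X\times X$ along the diagonal is relatively ample over $X$.
We pass to a reduction on which this still holds. By semicontinuity it suffices to bound $h^q(\Omega^r_X)$
there.

\vskip .2cm \noindent
(1) {\it The bundle $\sG$.} Let $M=H^l$ with $l=\lceil C_3Q/k\rceil$, and put $\sG=F_*M$. This is a vector
bundle of rank $Q^d$. We claim that, for a suitable $C_3$ and for $Q\gg0$:
\begin{itemize}
\item[(a)] $\sG$ is globally generated;
\item[(b)] $H^i(X,\Omega^r_X\otimes\sG^{\otimes m})=0$ for $i>0$ and $1\leq m\leq d$;
\item[(c)] on any smooth curve $\Gamma$ mapping to $X$, both $L_{\max}(\sG\vert_\Gamma)$ and
$L_{\max}(\Omega^r_X\vert_\Gamma)$ are at most $C\,A\cdot\Gamma$.
\end{itemize}

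By relative Serre vanishing, $H^{C_2j}$ separates $(kj-1)$-jets at all points for $j\gg0$. The fibre of
$\sG$ at $x$ is $M\otimes\sO_X/\fm_x^{[Q]}$, and $\fm_x^{dQ}\subset\fm_x^{[Q]}$. This gives (a).

By the projection formula, the group in (b) is
$$H^i\big(X,M\otimes F^*\Omega^r_X\otimes\sP(M)^{\otimes(m-1)}\big).$$
The bundle which appears here has a filtration whose pieces are products of $M^m$ with $m$ bundles that are
$Q$-small. So (b) follows from (\ref{reg}) and (\ref{charp})(5).

Finally, by (\ref{reg}) applied to the dual, every $Q$-small bundle is a subbundle of a sum of copies of
$H^{\lceil CQ/k\rceil}$. So its $L_{\max}$ on $\Gamma$ is at most $CQ\,A\cdot\Gamma$. The same bound
follows for $F^*\sG=\sP(M)$. Dividing by $Q$ gives (c).

From now on $Q$ is fixed, and large enough that also $Q^d\geq2d$.

\vskip .2cm \noindent
(2) {\it Reduction to global sections.} Put $a=\lfloor Q^d/2\rfloor$. By (a), a general choice $\varphi$
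of $a$ sections gives an exact sequence of vector bundles
$$0\to\sO_X^a\to\sG\to\sR\to0,\qquad Q^d/2\leq\rk\sR\leq2a.$$
The bundle $\sR^{\otimes j}$ has a left resolution by sums of copies of $\sG^{\otimes m}$ with
$0\leq m\leq j$. Hence by (b), the bundle $\Omega^r_X\otimes\sR^{\otimes j}\otimes\sG$ has no higher
cohomology for $j<d$. So the connecting maps
$$H^i(\Omega^r_X\otimes\sR^{\otimes(j+1)})\to H^{i+1}(\Omega^r_X\otimes\sR^{\otimes j})^{\oplus a}$$
are surjective for $i\geq0$ and $j<d$. Composing them, we obtain
$$a^q\,h^q(\Omega^r_X)\leq h^0(\Omega^r_X\otimes\sR^{\otimes q}).\eqno(**)$$

\vskip .2cm \noindent
(3) {\it The slopes of $\sR$.} Fix a point $x$. On the blow-up of $X$ at $x$, consider the smooth curves
$\Gamma$ cut out by $d-1$ members of a very ample multiple of $C_2A-E$. They satisfy
$$A\cdot\Gamma=C_2^{d-1}(A^d)\,(E\cdot\Gamma).$$
Choose countably many of them with Zariski dense union.

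The $s$-th Frobenius pull-back of $\sR\vert_\Gamma$ is the cokernel of the pull-back of $\varphi$. The
pull-back of $\sG\vert_\Gamma$ is generated by the Frobenius twist $W$ of the vector space $H^0(X,\sG)$,
and pulling back is a homeomorphism $H^0(X,\sG)^a\to W^a$. Since the field is uncountable, we can choose
$\varphi$ such that (\ref{GM}) applies for all our curves and all $s$.

In (\ref{GM}) the bundle $\sR^-$ is semistable of rank at most $Q^d$. So $\mu_{\max}(\sR^-\otimes\sR^-)$
exceeds $2\mu(\sR^-)$ by an amount bounded independently of $s$. Moreover
$$\mu(\sR^-)\leq p^s\mu(\sR\vert_\Gamma)\leq2p^s\mu(\sG\vert_\Gamma).$$
We divide the inequality of (\ref{GM}) by $p^s$, let $s\to\infty$, and use (c). The result is
$$L_{\max}(\sR\vert_\Gamma)\leq4L_{\max}(\sG\vert_\Gamma)\leq C\,A\cdot\Gamma.$$

\vskip .2cm \noindent
(4) {\it Conclusion.} Suppose that a non-zero section of $\Omega^r_X\otimes\sR^{\otimes q}$ vanishes to
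order $N$ at $x$. It is non-zero on one of our curves $\Gamma$, where it vanishes along the divisor
$NE\vert_\Gamma$. Hence
$$N\,(E\cdot\Gamma)\leq L_{\max}\big((\Omega^r_X\otimes\sR^{\otimes q})\vert_\Gamma\big)
\leq C\,A\cdot\Gamma,$$
and so $N\leq C\,A^d$. Thus the global sections inject into the jets of order $\lfloor C\,A^d\rfloor$ at
$x$. As $A^d\geq1$, this gives
$$h^0(\Omega^r_X\otimes\sR^{\otimes q})\leq\binom dr\,(2a)^q\cdot C\,(A^d)^d.$$
In $(**)$ the factor $a^q$ cancels, and the theorem is proved.
\end{proof}

\section{Back to Hyperk\"ahler Manifolds}

It remains to pass from the non-algebraic manifold of Theorem \ref{generic} to a projective one.

\begin{proof}[Proof of Theorem \ref{betti}]
Betti numbers are invariant under deformation. So we may assume that $(X,\alpha)$ is as in Theorem
\ref{generic}. Choose classes $A_i\in H^2(X,\bQ)$ converging to $\alpha$. By the local Torelli theorem
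\cite{Be83}, there are points $t_i\to0$ in the Kuranishi space such that $A_i$ has type $(1,1)$ on
$X_i=X_{t_i}$. By the stability theorem of Kodaira and Spencer, for large $i$ the class $A_i$ contains a
K\"ahler form, and these forms can be chosen to converge smoothly to a K\"ahler form in $\alpha$. So $X_i$
is projective and $A_i$ is an ample $\bQ$-divisor. We check the assumptions of Theorem \ref{hodge} for
large $i$.

The same stability theorem, applied to the family $\bP(T_{X_t})$, shows that $\xi+\pi^*A_i$ is K\"ahler.
So $T_{X_i}\langle A_i\rangle\simeq\Omega^1_{X_i}\langle A_i\rangle$ is ample.

Suppose that infinitely many $X_i$ contain a subvariety $Z_i$ of some fixed dimension $m>0$ with
$A_i^m\cdot Z_i<1$. The $Z_i$ have bounded volume. By Bishop's theorem a subsequence converges to a
non-zero effective $m$-cycle on $X$, whose $\alpha$-degree is at most $1$. This contradicts Theorem
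\ref{generic}(2).

Finally $A_i^{2n}\leq\int_X\alpha^{2n}+1\leq C$. So Theorem \ref{hodge} bounds all Hodge numbers of $X_i$,
and hence the Betti numbers of $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion follows from Theorems \ref{betti} and \ref{chern}, since a complex cobordism class is
determined by its Chern numbers. For the second, a finite \'etale cover $Y'$ of $Y$ is a product of a torus,
of hyperk\"ahler manifolds and of Calabi--Yau manifolds of dimension at least $3$ \cite{Be83}. Factors of
the last kind are projective and have no holomorphic $2$-forms, so they are excluded by either assumption.
By Theorem \ref{betti} and the K\"unneth formula, the Betti numbers of $Y'$ are bounded in terms of the
dimension. We conclude since $b_k(Y)\leq b_k(Y')$.
\end{proof}

\end{document}
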